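\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\R{\mathbb R}
\def\Sn{\mathbb S^n}
\def\A{\mathcal A}
\def\M{\mathcal M}
\def\G{\mathcal G}
\def\E{\mathcal E}
\def\e{\varepsilon}
\def\pa{\partial}
\def\II{\mathrm{II}}
\def\Id{\mathrm{Id}}
\def\tr{\operatorname{tr}}
\def\Div{\operatorname{div}}
\def\Ric{\operatorname{Ric}}
\def\dist{\operatorname{dist}}

\title[Minkowski's inequality in symmetric spaces]{Minkowski's inequality in symmetric spaces\\ of nonpositive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In a simply connected symmetric space of nonpositive curvature, of any rank and of dimension at least ten, a closed convex hypersurface has at least the total mean curvature of the Euclidean sphere with the same area. Among smooth hypersurfaces, only Euclidean spheres give equality. In lower dimensions we obtain the inequality up to an explicit factor. The proof rests on a cutting argument which is valid in every Cartan--Hadamard manifold and reduces the problem to a lower bound on total Gauss--Kronecker curvature. In symmetric spaces that bound is obtained by counting eigenfunctions on a compact Lie group.
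\end{abstract}

\maketitle

\section{Introduction}

\subsection{Total mean curvature in nonpositive curvature}
This paper is about the {\it Minkowski inequality}
\begin{equation}\label{minkowski}
\int_\Sigma H\ \ge\ n\,|\Sn|^{1/n}\,|\Sigma|^{(n-1)/n},\qquad n\ge2,
\end{equation}
which holds for the boundary $\Sigma$ of every convex body in $\R^{n+1}$, see \cite{Sch}. Here $H$ is the sum of the principal curvatures. We ask whether \eqref{minkowski} remains true, with the same constant, in a {\it Cartan--Hadamard manifold} $M^{n+1}$, that is, in a complete simply connected manifold of nonpositive sectional curvature. Small geodesic spheres show that no larger constant is possible. Our main result (Theorem \ref{thm main}) gives a positive answer for all symmetric Cartan--Hadamard manifolds of dimension at least ten.

We need to work with convex sets which are not smooth and may have no interior. If $C\subset M$ is compact, convex and nonempty, we let $d_C$ be the distance from $C$ and set
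\[
C_s=\{d_C\le s\},\qquad \Sigma_s=\pa C_s,\qquad s>0.
\]
Then $\Sigma_s$ is a $C^{1,1}$ hypersurface. Its shape operator $\II\ge0$, taken with respect to the outer unit normal $\nu$, is defined almost everywhere, and $H=\tr\II$. The {\it area}, {\it total mean curvature} and {\it total curvature} of $C$ are
\begin{equation}\label{defs}
\A(C)=\lim_{s\to0^+}|\Sigma_s|,\qquad
\M(C)=\lim_{s\to0^+}\int_{\Sigma_s}H,\qquad
\G(C)=\limsup_{s\to0^+}\int_{\Sigma_s}\det\II .
\end{equation}
The limits exist by Lemma \ref{lemma parallel}. For a convex body with smooth boundary they are the usual integrals over $\pa C$. We write $\sigma_j$ for the $j$-th elementary symmetric function of the eigenvalues of a symmetric operator, and $\omega_k$ for the volume of the unit ball of $\R^k$, with $\omega_0=1$.

\subsection{What is known about \eqref{minkowski}}
The results closest to ours fall into three groups.

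\medskip

\noindent(a) {\it Dimension three.} Ghomi and Spruck \cite{GS2} proved \eqref{minkowski} in every Cartan--Hadamard $3$-manifold by means of the harmonic mean curvature flow; see \cite{Hong} for a refinement. The argument uses the Gauss--Bonnet theorem for surfaces.

\medskip

\noindent(b) {\it Constant curvature.} In $\R^{n+1}$, inequality \eqref{minkowski} extends to star-shaped mean convex hypersurfaces \cite{GL}. Mass transportation gives non-sharp versions of it without star-shapedness \cite{CW}. For inequalities of Minkowski and Alexandrov--Fenchel type in real hyperbolic space we refer to \cite{GaS,BHW,WZ}.

\medskip

\noindent(c) {\it Isoperimetry and total curvature.} The Euclidean isoperimetric inequality in Cartan--Hadamard manifolds is proved in recent preprints, see \cite{CGW,OAI,ADNR}. It compares area with volume and does not imply \eqref{minkowski} in any evident way. An older route to it, due to Kleiner \cite{Kl} in dimension three and to Ghomi and Spruck \cite{GS1} in general, passes through the {\it total curvature inequality}
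\begin{equation}\label{total}
\G(C)\ge|\Sn|.
\end{equation}
This inequality is known in real hyperbolic space \cite{GS1}, and under nullity or pinching conditions \cite{Gh1,Gh2}. Monge--Amp\`ere versions of it in real hyperbolic space are obtained in \cite{IRV}. That paper also reports very recent work of Ghomi and Stavroulakis on \eqref{total} in further classes of manifolds.

\medskip

We know of no earlier proof of \eqref{minkowski} for all convex hypersurfaces of a complex or quaternionic hyperbolic space of nonconstant curvature, or of an irreducible symmetric space of higher rank.

\subsection{Main results}
Let
\begin{equation}\label{gamma}
\gamma_n=\max\Big\{1,\ n\Big(\frac34\Big)^{n-1}\Big\}.
\end{equation}
Then $\gamma_n=1$ for $n\ge9$, and $\gamma_n\le27/16$ for every $n$.

\begin{theorem}[Minkowski's inequality in symmetric spaces]\label{thm main}
Let $M^{n+1}$, $n\ge2$, be a simply connected symmetric space of nonpositive curvature. Then every nonempty compact convex set $\Omega\subset M$ satisfies
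\begin{equation}\label{main}
\M(\Omega)\ \ge\ n\,\Big(\frac{|\Sn|}{\gamma_n}\Big)^{1/n}\A(\Omega)^{(n-1)/n}.
\end{equation}
In particular, if $\dim M\ge10$, then the sharp inequality \eqref{minkowski} holds for all closed convex hypersurfaces of $M$. In this case a smooth closed convex hypersurface gives equality if and only if $M=\R^{n+1}$ and the hypersurface is a round sphere.
\end{theorem}

The sharp statement thus covers the complex hyperbolic spaces of complex dimension at least five, the quaternionic ones of quaternionic dimension at least three, the Cayley hyperbolic plane, and $SL(m,\R)/SO(m)$ for $m\ge5$. It also covers all products of total dimension at least ten, with or without a Euclidean factor.

The main step of the proof makes no use of symmetry. It does for \eqref{minkowski} what \cite{Kl,GS1} do for the isoperimetric inequality.

\begin{theorem}[Total curvature controls the Minkowski constant]\label{thm reduction}
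Let $M^{n+1}$, $n\ge2$, be any Cartan--Hadamard manifold, and let $\Omega\subset M$ be nonempty, compact and convex. If $\G(C)\ge\Theta$ for every nonempty compact convex $C\subset\Omega$, then
\[
\gamma_n\,\M(\Omega)^n\ \ge\ n^n\,\Theta\,\A(\Omega)^{n-1}.
\]
\end{theorem}

To apply it we need the following fact.

\begin{proposition}\label{prop total}
In a simply connected symmetric space of nonpositive curvature, \eqref{total} holds for every nonempty compact convex set.
\end{proposition}

We prove Proposition \ref{prop total} in full. In view of the recent work mentioned in (c), we make no claim of priority for it.

\subsection{The special case of low dimensions}
When $4\le\dim M\le9$ our argument falls short of the sharp constant. It gives \eqref{minkowski} with the additional factor $\gamma_n^{-1/n}$, which is always larger than $0.83$. The loss enters through the number $3/4$ in Lemma \ref{lemma cut}, which is needed there to pay for the edge created by a cut. The question for general Cartan--Hadamard manifolds is also left open.

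\subsection{Organization of the paper}
Section \ref{sec count} contains a lower bound for Monge--Amp\`ere masses and the proof of Proposition \ref{prop total}. Theorems \ref{thm reduction} and \ref{thm main} are proved in Section \ref{sec var}. The facts about parallel sets used in both sections are collected in Appendix \ref{appendix}.

\section{Dimension counting argument}\label{sec count}

In $\R^N$, the gradient of a superlinear function covers the unit ball. This is the fact behind the mass transportation and ABP proofs of isoperimetry. On a curved space there is no fixed ball to be covered, and we replace its volume by the dimension of a space of holomorphic functions. The local estimate in Step 2 below is the one of Berman's local holomorphic Morse inequalities \cite{Be1}, and the localization to a contact set follows \cite{Be2}. The link between matrix coefficients and volumes goes back to Kazarnovskii \cite{Ka}.

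Let $U$ be a compact connected Lie group of dimension $N$, with a bi-invariant metric and Lie algebra $\mathfrak u$. Let $G$ be its complexification. We give $G$ the left-invariant metric for which $\mathfrak u$ and $i\mathfrak u$ are orthogonal and isometric. Then $X=G/U$ is a symmetric Cartan--Hadamard manifold of dimension $N$, with base point $o=U$. Its geodesics are the curves $s\mapsto g\,e^{sY}U$ with $Y\in i\mathfrak u$. The map $G\to X$ is a Riemannian submersion whose fibers have volume $|U|$. We identify functions on $X$ with right $U$-invariant functions on $G$.

\begin{lemma}\label{lemma MA}
Let $\varphi\in C^{1,1}_{\rm loc}(X)$ satisfy $\varphi(x)/d(x,o)\to+\infty$ as $x\to\infty$. Let $\Lambda$ be the set of points $x$ at which $\varphi$ is twice differentiable, $\nabla^2\varphi(x)>0$, and
\begin{equation}\label{contact}
\varphi(x)\le\varphi(y)+d(x,y)\qquad\forall y\in X.
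\end{equation}
Then $\int_\Lambda\det\nabla^2\varphi\ge\omega_N$.
\end{lemma}

\begin{proof}
{\it Step 1: A space of holomorphic functions.}
For $t\ge1$, let $V_t$ be the span of the eigenfunctions of $-\Delta_U$ with eigenvalue at most $t^2$. By Weyl's law,
\begin{equation}\label{weyl}
\lim_{t\to\infty}t^{-N}\dim V_t=(2\pi)^{-N}\,\omega_N\,|U|.
\end{equation}
By the Peter--Weyl theorem, $V_t$ is spanned by the matrix coefficients of the irreducible unitary representations $\varrho$ whose Casimir eigenvalue is at most $t^2$. These extend holomorphically to $G$. So we regard $V_t$ as a space of holomorphic functions on $G$, invariant under right translations.

Let $Y\in i\mathfrak u$ be a unit vector. The Casimir operator is the sum of the squares of the Hermitian operators $d\varrho(Y_j)$ over any orthonormal basis $\{Y_j\}$ of $i\mathfrak u$. Hence the eigenvalues of $d\varrho(Y)$ lie in $[-t,t]$. In particular, each $f\in V_t$ satisfies $|f(g)|\le c_f\,e^{t\,d(gU,o)}$. Since balls in $X$ have at most exponential volume growth,
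\[
\|f\|^2=\int_G|f|^2e^{-2t\varphi}
\]
is a Hilbert norm on $V_t$. Right translations by $U$ are unitary for this norm. Therefore
\[
K_t(g)=\sup\big\{|f(g)|^2:f\in V_t,\ \|f\|\le1\big\}
\]
is a function on $X$. It equals $\sum_j|f_j|^2$ for any orthonormal basis $\{f_j\}$, so
\begin{equation}\label{trace}
\dim V_t=|U|\int_XK_t\,e^{-2t\varphi}.
\end{equation}

Right translation by $e^{zY}$, $z\in\mathbb C$, acts on $V_t$ as $e^{zD}$, where $D$ has eigenvalues in $[-t,t]$. This action is unitary for imaginary $z$, so $D$ is self-adjoint and $\|e^{sD}\|\le e^{t|s|}$ for real $s$. It follows that
\begin{equation}\label{lip}
K_t(x)\le e^{2t\,d(x,y)}K_t(y)\qquad\forall x,y\in X.
\end{equation}

\medskip

\noindent{\it Step 2: Local bounds.}
Fix $x=gU$ and use the holomorphic chart
\[
z=a+ib\in\mathbb C^N\ \longmapsto\ g\exp\Big(\sum_jz_jY_j\Big).
\]
In this chart the volume element is $(1+O(|z|))\,da\,db$. Moreover, $\varphi\le\varphi(x)+\operatorname{Re}\ell(z)+c|z|^2$ with $\ell$ complex linear. We apply the mean value inequality to $fe^{-t\ell}$ on $\{|z|<t^{-1/2}\}$. For large $t$ this gives
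\begin{equation}\label{uniform}
t^{-N}K_t(x)\,e^{-2t\varphi(x)}\le c,
\end{equation}
with $c$ locally uniform in $x$.

Suppose now that $\varphi$ is twice differentiable at $x$, and let $S=\nabla^2\varphi(x)$. In the chart, the projection to $X$ equals $\exp_x(a)$ when $b=0$, and it equals $x$ when $a=0$. So the quadratic term in the Taylor expansion of $\varphi$ is
\[
q(z)=\tfrac12S(a,a)+\beta(a,b)
\]
for some real bilinear form $\beta$. The form $(q(z)-q(iz))/2$ is the real part of a holomorphic quadratic. Hence
\[
\varphi=\varphi(x)+\operatorname{Re}P(z)+L(z)+o(|z|^2),
\]
where $P$ is a holomorphic polynomial with $P(0)=0$, and
\[
L(z)=\frac{q(z)+q(iz)}2=\frac{S(a,a)+S(b,b)}4+\frac{\beta(a,b)-\beta(b,a)}2.
\]
The form $L$ is invariant under $z\mapsto e^{i\alpha}z$. We apply the mean value inequality to $fe^{-tP}$ on these circles and integrate against $e^{-2tL}$ over $\{|z|<Rt^{-1/2}\}$. For every $R>0$ we obtain
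\[
\limsup_{t\to\infty}\,t^{-N}K_t(x)\,e^{-2t\varphi(x)}\le\Big(\int_{|z|<R}e^{-2L}\Big)^{-1}.
\]
The last term of $L$ is odd in $b$. Symmetrizing in $b$ and using $\cosh\ge1$, we get
\[
\int_{|z|<R}e^{-2L}\ge\int_{|z|<R}e^{-(S(a,a)+S(b,b))/2}\,da\,db.
\]
As $R\to\infty$, the right-hand side tends to $(2\pi)^N/\det S$ if $S>0$, and to $+\infty$ otherwise.

\medskip

\noindent{\it Step 3: Conclusion.}
By \eqref{lip} and \eqref{uniform}, for each fixed $y$ and large $t$,
\begin{equation}\label{decay}
t^{-N}K_t(x)\,e^{-2t\varphi(x)}\le c(y)\,e^{-2t(\varphi(x)-\varphi(y)-d(x,y))}.
\end{equation}
So the left-hand side tends to zero wherever \eqref{contact} fails. Together with Step 2, this shows that
\[
\limsup_{t\to\infty}\,t^{-N}K_t\,e^{-2t\varphi}\le(2\pi)^{-N}\,1_\Lambda\det\nabla^2\varphi\qquad\text{a.e. on }X.
\]
Outside a compact set we have $\varphi(x)-\varphi(o)\ge2d(x,o)$. Thus \eqref{uniform} and \eqref{decay} with $y=o$ provide an integrable majorant for all large $t$. The lemma follows from \eqref{weyl}, \eqref{trace} and Fatou's lemma.
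\end{proof}

\begin{proof}[Proof of Proposition \ref{prop total}]
{\it Step 1: An embedding.}
The space $M$ is isometric to a complete totally geodesic submanifold of some $X=G/U$ as above; see \cite{He}. Indeed, for an irreducible noncompact factor with Cartan decomposition $\mathfrak k\oplus\mathfrak p$, take $\mathfrak u=\mathfrak k\oplus i\mathfrak p$ with the appropriate multiple of the Killing form. Then $\mathfrak p$ is a Lie triple system in $i\mathfrak u$. For the Euclidean factor take a torus, and finally take products.

Let $k=N-n-1$. Let $\pi:X\to M$ be the nearest point projection, and let $\rho=\dist(\cdot,M)$. The normal exponential map of $M$ is a diffeomorphism. Hence $\pi$ is a smooth $1$-Lipschitz submersion, and $\rho^2$ is smooth and convex. Given $C$, we set $f=d_C^2/2$ on $M$ and
\[
\psi=f\circ\pi+\rho^2/2\qquad\text{on }X.
\]
Then $\psi\in C^{1,1}_{\rm loc}(X)$ by Lemma \ref{lemma parallel}, and $\psi\ge\dist(\cdot,C)^2/4$.

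We apply Lemma \ref{lemma MA} to $\varphi=\psi/\e$, and call $\Lambda_\e$ the resulting set. On $\Lambda_\e$, condition \eqref{contact} gives $|\nabla\psi|\le\e$ and $\psi\le\e\dist(\cdot,C)$. In particular $\dist(\cdot,C)\le4\e$ there. Below, $c$ denotes constants independent of the small number $\e$.

\medskip

\noindent{\it Step 2: The Hessian on $\Lambda_\e$.}
Split $TX=W\oplus W^\perp$, where $W^\perp=\ker d\pi$. At points of $M$ we have $W=TM$, and $\nabla^2(\rho^2/2)$ is the orthogonal projection onto $W^\perp$. Also, $\nabla d\pi$ vanishes on $W\times W$ at such points, because $M$ is totally geodesic.

The function $h\mapsto\nabla^2\rho^2(h,h)$ on the unit sphere bundle of $W$ is smooth, nonnegative, and zero over $M$. It is therefore $O(\rho^2)$ near $C$. Moreover, almost everywhere on $\Lambda_\e$,
\[
\nabla^2(f\circ\pi)=\nabla^2f(d\pi,d\pi)+df(\nabla d\pi),\qquad|df|\le4\e.
\]
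We deduce that
\[
\nabla^2\psi\le\nabla^2f(d\pi,d\pi)+c\e^2\,\Id\quad\text{on }W,\qquad
\nabla^2\psi\le(1+c\e)\,\Id\quad\text{on }W^\perp.
\]
The singular values of $d\pi|_W$ lie in $[1-c\e,1]$. The determinant of a positive matrix is at most the product of the determinants of its diagonal blocks. Hence
\[
\det\nabla^2\psi\le(1+c\e)\,\det(\nabla^2f+c\e^2\,\Id)\circ\pi\qquad\text{a.e. on }\Lambda_\e.
\]
Finally, $\nabla(f\circ\pi)\in W$ and $\nabla\rho^2\in W^\perp$. So $|\nabla\psi|\le\e$ implies
\[
(d_C\circ\pi)^2+\rho^2\le\eta^2,\qquad\text{where }\eta=(1+c\e)\,\e.
\]

\medskip

\noindent{\it Step 3: Integration.}
We integrate in normal coordinates about $M$. Lemma \ref{lemma MA} and Step 2 give
\[
\omega_N\le(1+c\e)\,\e^{-N}\,\omega_k\int_{C_\eta}(\eta^2-d_C^2)^{k/2}\det(\nabla^2f+c\e^2\,\Id).
\]
Almost everywhere on $C$ we have $\nabla^2f=0$, so $C$ contributes $O(\e^{n+1})$. For almost every $s\in(0,\eta)$ we have $\nabla^2f=1\oplus s\,\II$ almost everywhere on $\Sigma_s$. By Lemma \ref{lemma parallel}(i),
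\[
\int_{\Sigma_s}\det(s\,\II+c\e^2\,\Id)\le s^n\int_{\Sigma_s}\det\II+c\,\e^{n+1}.
\]
Using the coarea formula and letting $\e\to0^+$, we find
\[
\omega_N\le\G(C)\,\omega_k\int_0^1(1-s^2)^{k/2}s^n\,ds=\G(C)\,\frac{\omega_N}{|\Sn|}.\qedhere
\]
\end{proof}

\section{Study of a variational problem}\label{sec var}

Except in the last proof, $M^{n+1}$ is now an arbitrary Cartan--Hadamard manifold. As in the arguments of Almgren \cite{Al} and Kleiner \cite{Kl}, we bound the total curvature of an extremal set from above. We have no regularity for that set beyond convexity, so we vary it only by cutting off small caps.

\subsection{Cutting off a cap}
For $\lambda>0$, let $\Gamma_\lambda$ be the open set of those positive definite operators $Q$ on an $n$-dimensional Euclidean space which satisfy
\begin{equation}\label{cone}
2\sigma_2(Q)>\lambda\tr Q,\qquad\tr Q-\|Q\|>\tfrac34\,\lambda.
\end{equation}
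Here $\|Q\|$ is the largest eigenvalue.

\begin{lemma}\label{lemma algebra}
If $Q>0$ and $Q\notin\Gamma_\lambda$, then
\[
\det Q\le\gamma_n\Big(\frac\lambda{n-1}\Big)^{n-1}\,\frac{\tr Q}n.
\]
\end{lemma}

\begin{proof}
Let $p_j=\sigma_j(Q)/\binom nj$. By Newton's inequalities the ratios $p_{j+1}/p_j$ are nonincreasing. Hence
\begin{equation}\label{newton}
\det Q\le p_1\Big(\frac{p_2}{p_1}\Big)^{n-1}=\frac{\tr Q}n\,\Big(\frac{2\sigma_2(Q)}{(n-1)\tr Q}\Big)^{n-1}.
\end{equation}
This settles the case in which the first condition in \eqref{cone} fails. If the second one fails, we apply the arithmetic-geometric mean inequality to the $n-1$ smallest eigenvalues and get
\[
\det Q\le\tr Q\,\Big(\frac{3\lambda}{4(n-1)}\Big)^{n-1}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lemma cut}
Let $C\subset M$ be a compact convex set with more than one point, and let $B$ be a closed ball centered at $p\in C$. Let $u$ be smooth near $B$, with
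\[
|\nabla u|=1,\qquad u(p)=0,\qquad u<0\ \text{ on }(C\cap B)\setminus\{p\}.
\]
Assume that the shape operator $Q=\nabla^2u|_{\nabla u^\perp}$ of the level sets of $u$ belongs to $\Gamma_\lambda$ at each point of $B$. Then, for almost every small $\delta>0$, the set
\[
C^\delta=C\setminus\{x\in B:u(x)>-\delta\}
\]
is nonempty, compact and convex, and
\begin{equation}\label{cut}
\M(C)-\M(C^\delta)\ge\lambda\big(\A(C)-\A(C^\delta)\big).
\end{equation}
Moreover, $C^\delta\to C$ in the Hausdorff distance as $\delta\to0^+$.
\end{lemma}

\begin{proof}
The last claim holds because the removed caps shrink to $p$, which is not isolated in $C$.

\medskip

\noindent{\it Step 1: Reduction to smooth bodies.}
Choose $\delta_0>0$ such that $u<-\delta_0$ on $C\cap\pa B$ and at some point $p_0\in C\cap B$.

There are smooth convex bodies $D_i\supset C$ converging to $C$. To see this, note that $d_C+\e\,d(p,\cdot)^2$ is strictly convex. By the theorem of Greene and Wu \cite{GW}, it can be uniformly approximated by smooth convex functions, and we take suitable sublevel sets of these. We may assume that $u<-\delta_0$ on each $D_i\cap\pa B$. By Sard's theorem, for almost every $\delta\in(0,\delta_0)$ the level set $\{u=-\delta\}$ meets every $\pa D_i$ transversally in $B$. Fix such a $\delta$.

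The sets $C^\delta$ and $D_i^\delta$ contain $p_0$. They are compact, because the removed caps stay away from $\pa B$. They are also convex. Otherwise some geodesic segment would cross a cap, with $u=-\delta$ at its ends and $u>-\delta$ in between, whereas $u$ is convex on $B$.

We have $C^\delta\subset D_i^\delta$ and $D_i^\delta\to C^\delta$. By Lemma \ref{lemma parallel}(iii), it is enough to prove \eqref{cut} for $D=D_i$. Inside $B$, set
\[
R=D\cap\{u\ge-\delta\},\quad S=\pa D\cap\{u\ge-\delta\},\quad S_0=D\cap\{u=-\delta\},\quad E=S\cap S_0.
\]
Let $\theta$ be the angle between $\nu$ and $\nabla u$ on $S$. Then $\theta<\pi$. Indeed, a point with $\nu=-\nabla u$ would minimize the convex function $u$ on $D\cap B$, while $u(p_0)<-\delta$.

The parallel hypersurface of $D^\delta$ at distance $t$ consists of the parallel images of the two faces of $D^\delta$, together with a sector over the edge $E$. The sector has area $t\int_E\theta+O(t^2)$. By Lemma \ref{lemma parallel}(ii),
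\begin{equation}\label{differences}
\begin{split}
\M(D)-\M(D^\delta)&=\int_SH-\int_{S_0}\tr Q-\int_E\theta,\\
\A(D)-\A(D^\delta)&=|S|-|S_0|.
\end{split}
\end{equation}

\medskip

\noindent{\it Step 2: A vector field on the cap.}
Consider the tangent field
\[
Z=\frac\theta{\sin\theta}\,\nabla^Su.
\]
It is smooth, because $\theta/\sin\theta$ is a smooth function of $\cos\theta\in(-1,1]$. Where $\theta>0$, define unit vectors $e\perp\nu$ and $e'\perp\nabla u$ by
\[
\nabla u=\cos\theta\,\nu+\sin\theta\,e,\qquad e'=-\sin\theta\,\nu+\cos\theta\,e.
\]
Write $q=Q(e',e')$. Since $\nabla^2u(\nabla u,\cdot)=0$, we have
\[
\Delta_Su=(\tr Q-q)+q\cos^2\theta-H\cos\theta.
\]
Differentiating $\cos\theta=\langle\nabla u,\nu\rangle$ along $e$ gives
\[
e(\theta)=q\cos\theta-\II(e,e).
\]
Since $\sin\theta\,(\theta/\sin\theta)'=1-\theta\cot\theta$, we obtain
\[
\Div_SZ=\cos\theta\,\tr Q+\Big(\frac\theta{\sin\theta}-\cos\theta\Big)(\tr Q-q)-H+(1-\theta\cot\theta)\big(H-\II(e,e)\big).
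\]
The last term is nonnegative, as $\II\ge0$. Next, the function $3\theta-4\sin\theta+\sin\theta\cos\theta$ vanishes at $0$ and has derivative $2(1-\cos\theta)^2\ge0$. Thus
\[
\frac\theta{\sin\theta}-\cos\theta\ge\frac43\,(1-\cos\theta).
\]
Using the second condition in \eqref{cone}, we conclude that
\[
H+\Div_SZ\ge\cos\theta\,\tr Q+\lambda(1-\cos\theta).
\]
This also holds where $\theta=0$, since there $\Div_SZ=\tr Q-H$.

The outer conormal of $S$ along $E$ is $-e$, and $Z=\theta e$ there. The divergence theorem on $S$ therefore gives
\begin{equation}\label{cap}
\int_S(H-\lambda)-\int_E\theta\ \ge\ \int_S(\tr Q-\lambda)\cos\theta.
\end{equation}

\medskip

\noindent{\it Step 3: From the cap to its base.}
By the Riccati equation, $\langle\nabla\tr Q,\nabla u\rangle=-\tr Q^2-\Ric(\nabla u,\nabla u)$. Since $\Ric\le0$, the first condition in \eqref{cone} gives
\[
\Div\big((\tr Q-\lambda)\nabla u\big)=2\sigma_2(Q)-\lambda\tr Q-\Ric(\nabla u,\nabla u)\ge0.
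\]
Integrating over $R$, we get
\[
\int_S(\tr Q-\lambda)\cos\theta\ge\int_{S_0}(\tr Q-\lambda).
\]
Together with \eqref{cap} and \eqref{differences}, this proves \eqref{cut}.
\end{proof}

\subsection{Minimizers and their total curvature}

\begin{proof}[Proof of Theorem \ref{thm reduction}]
We may assume that $\A(\Omega)>0$. Fix a number $\kappa>\M(\Omega)/\A(\Omega)^{(n-1)/n}$. It is enough to show that
\begin{equation}\label{goal}
\Theta\le\gamma_n\,(\kappa/n)^n.
\end{equation}

\medskip

\noindent{\it Step 1: Choice of a minimizer.}
The nonempty compact convex subsets of $\Omega$ form a compact space in the Hausdorff distance. By Lemma \ref{lemma parallel}(iii), the functional
\[
\E(C)=\M(C)-\kappa\,\A(C)^{(n-1)/n}
\]
is continuous on it. Among the minimizers of $\E$, choose one, $C$, which maximizes $\int_{\Omega_1}d_C$. Then no proper subset of $C$ is a minimizer. Since $\E(C)\le\E(\Omega)<0$, we have
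\begin{equation}\label{negative}
\A(C)>0,\qquad\M(C)<\kappa\,\A(C)^{(n-1)/n}.
\end{equation}
In particular, $C$ is not a point. Fix any
\[
\lambda>\lambda_0=\frac{n-1}n\,\kappa\,\A(C)^{-1/n}.
\]

We claim that there is no function $u$ satisfying the assumptions of Lemma \ref{lemma cut} for this $C$ and this $\lambda$. Otherwise $\A(C^\delta)\le\A(C)$ and $\A(C^\delta)\to\A(C)$. So, for almost every small $\delta$,
\[
\kappa\big(\A(C)^{(n-1)/n}-\A(C^\delta)^{(n-1)/n}\big)\le\lambda\big(\A(C)-\A(C^\delta)\big)\le\M(C)-\M(C^\delta).
\]
The proper subset $C^\delta$ would then be a minimizer, which is a contradiction.

\medskip

\noindent{\it Step 2: Transfer to the parallel hypersurfaces.}
We show that there is a constant $c_0>0$ such that, for all small $s>0$,
\begin{equation}\label{excluded}
\II-c_0s\,\Id\notin\Gamma_\lambda\qquad\text{a.e. on }\Sigma_s.
\end{equation}
Let $x\in\Sigma_s$ be a point where $\nu$ is differentiable, and let $p$ be the nearest point of $C$. We identify $T_pM$ with $T_xM$ by parallel transport along the segment from $p$ to $x$. We write $\nu$ for $\nu(x)$, and $y'$ for the component of a vector $y$ orthogonal to $\nu$. The function
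\[
\zeta(\exp_xy)=\langle y,\nu\rangle+\tfrac12(\II-s\,\Id)(y',y')
\]
is nonpositive on $C_s$ near $x$. By Lemma \ref{lemma parallel}(i), $|\nabla^2\zeta(x)|\le c/s$.

Extend $\nu\in T_pM$ to a unit vector field $V$ by parallel transport along the geodesics issuing from $p$. Set $F(z)=\exp_z(sV(z))$. Then $F(p)=x$ and $F(C)\subset C_s$. Since $\nabla V(p)=0$, the vector $dF_p(y)$ is the value at time $s$ of the Jacobi field with initial data $(y,0)$. Hence
\[
dF_p=\Id+O(s^2),\qquad\langle dF_p(y),\nu\rangle=\langle y,\nu\rangle.
\]
Also $(\nabla dF)_p=O(s)$, since $F$ depends smoothly on $s$ and is the identity when $s=0$. These bounds are uniform in $p\in\Omega$ and $\nu$.

It follows that the smooth function $w=\zeta\circ F$ is nonpositive on $C$ near $p$, and that
\[
w(p)=0,\qquad\nabla w(p)=\nu,\qquad\nabla^2w(p)\big|_{\nu^\perp}>\II-c_0s\,\Id,
\]
with $c_0$ independent of $x$ and $s$. Put $Q=\II-c_0s\,\Id$. Near $p$, let $u$ be the signed distance from the hypersurface
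\[
\big\{\exp_py:\langle y,\nu\rangle=-\tfrac12Q(y',y')\big\},
\]
with $\nabla u(p)=\nu$. This hypersurface has shape operator $Q$ at $p$. By the strict inequality above, $u<0$ on $\{w\le0\}\setminus\{p\}$ near $p$, and hence on $C\setminus\{p\}$ near $p$. If $Q$ belonged to the open set $\Gamma_\lambda$, then $u$ would satisfy the assumptions of Lemma \ref{lemma cut} on a small ball. This contradicts Step 1 and proves \eqref{excluded}.

\medskip

\noindent{\it Step 3: The total curvature of $C$.}
We claim that, almost everywhere on $\Sigma_s$,
\begin{equation}\label{pointwise}
\det\II\le\gamma_n\Big(\frac\lambda{n-1}\Big)^{n-1}\frac Hn+c_0s\,\sigma_{n-1}(\II).
\end{equation}
If the least eigenvalue of $\II$ is at most $c_0s$, then the last term alone bounds $\det\II$. Otherwise $Q=\II-c_0s\,\Id$ is positive, and $\det\II\le\det Q+c_0s\,\sigma_{n-1}(\II)$. In that case \eqref{pointwise} follows from \eqref{excluded} and Lemma \ref{lemma algebra}.

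We integrate \eqref{pointwise} over $\Sigma_s$. By Lemma \ref{lemma parallel}(i), the last term contributes $O(s)$. We let $s\to0^+$ and then $\lambda\to\lambda_0$. Using \eqref{negative}, we arrive at
\[
\Theta\le\G(C)\le\gamma_n\Big(\frac{\lambda_0}{n-1}\Big)^{n-1}\frac{\M(C)}n\le\gamma_n\Big(\frac\kappa n\Big)^n,
\]
which is \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
Inequality \eqref{main} follows from Proposition \ref{prop total} and Theorem \ref{thm reduction}. Euclidean spheres give equality in \eqref{minkowski}.

Conversely, let $n\ge9$, and let $\Omega$ be a smooth convex body whose boundary $\Sigma$ gives equality. Then $\Omega$ minimizes $\M-n|\Sn|^{1/n}\A^{(n-1)/n}$ among all compact convex sets. Let $\Sigma_+$ be the open subset of $\Sigma$ where $\II>0$. Small normal variations with compact support in $\Sigma_+$ preserve convexity. The first variation formulas thus give
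\begin{equation}\label{EL}
2\sigma_2(\II)-\Ric(\nu,\nu)=\lambda H\quad\text{on }\Sigma_+,\qquad\lambda=(n-1)\Big(\frac{|\Sn|}{|\Sigma|}\Big)^{1/n}.
\end{equation}
By Proposition \ref{prop total}, \eqref{newton} and \eqref{EL},
\[
|\Sn|\le\int_{\Sigma_+}\det\II\le\Big(\frac\lambda{n-1}\Big)^{n-1}\frac{\M(\Omega)}n=|\Sn|.
\]
Hence $\Sigma_+$ is nonempty, and on it $\Ric(\nu,\nu)=0$ and equality holds in \eqref{newton}. This forces $\II=\frac\lambda{n-1}\Id$ on $\Sigma_+$. So $\Sigma_+$ is also closed, and therefore $\Sigma_+=\Sigma$.

Write $M=\R^l\times M'$, where $M'$ has negative definite Ricci tensor. We have shown that $\nu$ is everywhere tangent to the Euclidean factor. If $M'$ were not a point, this would fail at a point of $\Omega$ farthest from a slice $\R^l\times\{o'\}$. Thus $M=\R^{n+1}$, and the umbilic hypersurface $\Sigma$ is a round sphere.
\end{proof}

\appendix

\section{Parallel sets of convex sets}\label{appendix}

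\begin{lemma}\label{lemma parallel}
Let $B$ be a closed ball in a Cartan--Hadamard manifold $M^{n+1}$. There are $c>0$ and $\tau\in(0,1]$ such that the following hold for all nonempty compact convex sets $C\subset B$.
\begin{enumerate}
\item[(i)] The function $d_C^2$ belongs to $C^{1,1}_{\rm loc}(M)$. For $0<s\le1$ we have $0\le\II\le(c/s)\,\Id$ a.e.\ on $\Sigma_s$, and $\int_{\Sigma_s}\sigma_j(\II)\le c$ for $0\le j\le n$.
\item[(ii)] The limits defining $\A(C)$ and $\M(C)$ in \eqref{defs} exist, and
\[
\big|\,|\Sigma_t|-\A(C)-t\,\M(C)\,\big|\le c\,t^2\qquad\forall t\in(0,\tau].
\]
\item[(iii)] $\A$ is monotone under inclusion. Both $\A$ and $\M$ are continuous in the Hausdorff distance.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $d_C$ is convex, and $d_C^2=\min_{p\in C}d(\cdot,p)^2$ is locally semiconcave. Hence $d_C^2\in C^{1,1}_{\rm loc}$ and $\II\ge0$. Each point of $\Sigma_s$ lies on a ball of radius $s$ contained in $C_s$, which gives the upper bound on $\II$.

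If $D\subset D'$ are convex bodies, the nearest point projection onto $D$ is $1$-Lipschitz and maps $\pa D'$ onto $\pa D$. So $|\pa D|\le|\pa D'|$. In particular, $a_C(s)=|\Sigma_s|$ is monotone in both $C$ and $s$, and it is uniformly bounded for $s\le2$.

The map $\Phi_t(x)=\exp_x(t\nu)$ is a Lipschitz bijection from $\Sigma_s$ onto $\Sigma_{s+t}$. In a parallel frame, the Jacobi equation gives
\[
d\Phi_t=J_0+J_1\,\II,\qquad J_0=\Id+O(t^2),\qquad J_1=t\,\big(\Id+O(t^2)\big).
\]
Since $\II\ge0$, this means that $d\Phi_t=(\Id+O(t^2))(\Id+t\,\II)$, with an error bound independent of $\II$. So, if $\tau$ is small,
\[
a_C(s+t)=\big(1+O(t^2)\big)\sum_{j=0}^nt^j\int_{\Sigma_s}\sigma_j(\II)\qquad\forall t\in(0,\tau].
\]
Taking $t=\tau$ completes the proof of (i). It then follows that
\[
\Big|a_C(s+t)-a_C(s)-t\int_{\Sigma_s}H\Big|\le c\,t^2.
\]
Thus $a_C$ is Lipschitz, uniformly in $C$. As $s\to0^+$, the upper and lower limits of $\int_{\Sigma_s}H$ differ by at most $2ct$ for every $t\in(0,\tau]$. This proves (ii).

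The monotonicity of $\A$ follows from that of $a_C$. Finally, let $C$ and $C'$ be at a small Hausdorff distance $\delta$. Then $a_C(t)\le a_{C'}(t+\delta)$, and the same holds with $C$ and $C'$ exchanged. So $|a_C(t)-a_{C'}(t)|\le c\delta$. Letting $t\to0^+$ gives $|\A(C)-\A(C')|\le c\delta$. Taking $t=\sqrt\delta$ in (ii) then gives $|\M(C)-\M(C')|\le c\sqrt\delta$.
\end{proof}

\end{document}
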